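\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Coro}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Exa}[Thm]{Example}
\newtheorem{Def}[Thm]{Definition}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\bd{\partial}
\def\tri{\mathcal{T}}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\tw}{tw}

\begin{document}

\title[Layered triangulations are asymptotically minimal]{Layered triangulations of lens spaces\\ are asymptotically minimal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Matveev, and Jaco and Rubinstein, conjectured that every triangulation of the lens space $L(p,q)$ has at least $s-3$ tetrahedra, where $s$ is the sum of the partial quotients of $p/q$. We prove that at least $s-C\sqrt{s}$ tetrahedra are needed, for a universal constant $C$. The proof uses three tools (normal tori, length norms on their homology, and one-sided surfaces in branched covers).

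We also determine the complexity of solid tori and of all other elliptic 3--manifolds, up to an error of the same order.
\end{abstract}

\maketitle

\section{Introduction}

A triangulation obtained from the geometry of a 3--manifold is often the smallest one known, but it is rarely possible to show that nothing smaller exists. Lens spaces are the basic test case. Hodgson, Rubinstein, Segerman and Tillmann~\cite{HRST} construct triangulations with essential edges from cut loci in manifolds of constant curvature. They point out that, by work of Anisov~\cite{An} and Gu\'eritaud~\cite{Gu}, the construction applied to a lens space gives its standard layered triangulation.

Suppose $0<q<p$ and $p>3$, and let $s(p,q)$ be the sum of the partial quotients of $p/q$. The layered triangulation of $L(p,q)$ has $s(p,q)-3$ tetrahedra. Matveev~\cite{Ma} and Jaco and Rubinstein~\cite{JR} conjectured that this number is the \emph{complexity} $c(L(p,q))$, the least number of tetrahedra in any triangulation. In this paper, the conjecture is proved asymptotically for all lens spaces. Theorem~\ref{thm:main} states that
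\[
c(L(p,q))\;\ge\; s(p,q)-C\sqrt{s(p,q)}
\]
for a universal constant $C$. In particular, $c(L(p,q))/s(p,q)\to 1$ as $p\to\infty$, uniformly in $q$. We do not prove the exact conjecture, and our constant $C$ is very large.\\

The exact complexity is known for certain infinite families. These include $L(2k,1)$ and $L(4k,2k-1)$, by Jaco, Rubinstein and Tillmann~\cite{JRT1,JRT2}, and $L(3k,1)$, by Hobkirk and Spreer~\cite{HS}. The proofs use torsion of order two or three in homology. Matveev and Pervova~\cite{MP} gave a general lower bound that is logarithmic in $p$, and Cha~\cite{Cha} gave a linear one for $L(p,1)$. The closest earlier result is due to Lackenby and Purcell~\cite{LP2}, who proved that $c(L(p,q))\ge \varepsilon\, s(p,q)$ for a very small universal $\varepsilon>0$.

The sharp bounds above need homology that a general lens space does not have. We create such homology by passing to a branched cover. The difficulty is to find, in an arbitrary triangulation, a branch locus that is short and whose knot type is known. This is overcome in the first two of three steps.

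The first step sweeps across the lens space with a sequence of Heegaard tori. Successive tori differ by replacing a disc or removing a fold, and the total perimeter of these changes is linear in the number $n$ of tetrahedra. The use of normal tori, almost normal tori and parallelity bundles here follows Lackenby and Purcell~\cite{LP1,LP2}.

The second step assigns to each torus a position in the Farey tessellation. While all essential curves on the tori are longer than $A$, the position moves a total distance of only $O(n/A)$. Hence there are torus knots of length at most $A$ whose slopes are close to the two meridians.

The third step branches over these knots, at a cost of $O(A)$ extra tetrahedra per sheet. The cover has three $\Z_2$--homology classes which together detect almost every tetrahedron of the layered triangulation. A bound of Jaco, Rubinstein and Tillmann~\cite{JRT3}, in the form given by Nakamura~\cite{Na}, then applies. Unbranched covers were used to bound complexity in~\cite{JRT2}, and three such classes were used for punctured torus bundles in~\cite{JRST}.\\

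In the last section, we take $A=\sqrt{s(p,q)}$ to obtain the main theorem, and deduce the corresponding results for solid tori and for the remaining elliptic manifolds.

\section{Preliminaries}

This section fixes notation and states the three results that we use without proof.

\subsection{Conventions}

We work in the PL category. A triangulation is a finite collection of tetrahedra with faces identified in pairs. It need not be simplicial, and may have any number of vertices. The letter $C$ denotes a universal positive constant, which may change from one occurrence to the next. Constants implicit in $O(\cdot)$ are also universal.

\subsection{Slopes}\label{sec:slopes}

Slopes on a torus are the vertices of the Farey tessellation. Two slopes are joined by an edge if their intersection number $\Delta$ is one. An edge \emph{separates} two slopes or open triangles if they lie strictly on opposite sides of it. Thus an edge does not separate its own endpoint from anything. Let $D(x,y)$ be the number of edges separating $x$ from $y$. On triangles, $D$ is the distance in the dual tree.

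For each slope $\alpha$, fix a basis $(\alpha,\beta)$ of the first homology. Every other slope is a multiple of $\beta+x\alpha$ for a unique $x\in\Q$, called its \emph{$\alpha$--coordinate}. For $x\in\R$, let $\tau(\alpha,x)$ be the triangle with vertices
\[
\alpha,\qquad \beta+\lfloor x\rfloor\alpha,\qquad \beta+(\lfloor x\rfloor+1)\alpha .
\]
Suppose $\nu$ has $\alpha$--coordinate $x$. Then every edge separating $\nu$ from $\tau(\alpha,x)$ also separates $\nu$ from $\alpha$, and there are fewer than $\Delta(\alpha,\nu)$ such edges.

Let $\mu_1$ and $\mu_2$ be the meridians of the two Heegaard solid tori of $L(p,q)$. The continued fraction algorithm gives
\begin{equation}\label{eq:D}
D(\mu_1,\mu_2)=s(p,q)-1 .
\end{equation}

\subsection{Core curves and level tori}\label{sec:cores}

\begin{Thm}[Lackenby and Schleimer \cite{LS}]\label{thm:LS}
Let $M$ be a lens space other than $\R P^3$ and the prism manifolds $L(4k,2k\pm1)$, and let $\tri$ be any triangulation of $M$. Then the 1--skeleton of the 139th barycentric subdivision of $\tri$ contains the union of the two core curves of a genus one Heegaard splitting.
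\end{Thm}

Until the last section, fix such a lens space $M$ and a triangulation $\tri$ with $n$ tetrahedra. In the 139th subdivision, divert one edge of each core through the barycentre of an adjacent tetrahedron, and then subdivide three more times. The result is a simplicial triangulation $\tri'$ with $O(n)$ tetrahedra, in which each core contains an edge of bounded degree. The frontiers of regular neighbourhoods of the cores are disjoint normal tori. Let $X\cong T^2\times I$ be the region between them. A \emph{level torus} is a torus in $X$ parallel to the boundary components. We identify its homology with $H_1(X)$.

The \emph{length} $\ell(c)$ of a path $c$ in general position is the number of times it crosses the 2--skeleton of $\tri'$. On the two components of $\bd X$, the slopes $\mu_1$ and $\mu_2$ respectively are represented by curves of length at most $C$.

For a level torus $F$ in general position and $\gamma\in H_1(X)$, let $|\gamma|_F$ be the least length of a closed curve on $F$ in the class $\gamma$. Curves in independent classes must meet. Moreover, resolving the crossings of a curve that represents $k$ times a slope gives at least $k$ simple curves of that slope. It follows that $|\cdot|_F$ is subadditive and homogeneous, and that each slope has a simple representative of least length. If $F$ meets the tetrahedra in discs, then $|\cdot|_F$ extends to a norm on $H_1(X;\R)$. Since it is integral on the lattice, its unit ball is a rational polygon (see \cite{Schr,Thu}). Let $\sys(F)$ be the least norm of a slope.

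\subsection{Almost normal tori}

Normal surfaces are taken with respect to $\tri'$. The following is the standard consequence of thin position, due to Rubinstein~\cite{Ru}, Thompson~\cite{Tho} and Stocking~\cite{St}; see also \cite[Theorem 6.2.2]{Sc}.

\begin{Thm}\label{thm:AN}
Let $W\subset X$ be the region between two disjoint normal level tori that are not normally parallel. Suppose that $W$ contains no vertex and no normal sphere, and that each normal level torus in $W$ is normally parallel to a component of $\bd W$. Then the interior of $W$ contains a level torus that is normal except for exactly one octagon.
\end{Thm}

An almost normal level torus with a tube cannot occur here, since compressing the tube would leave a normal sphere.

\subsection{The $\Z_2$--Thurston norm}

Let $Z$ be a closed 3--manifold and $\varphi\in H_2(Z;\Z_2)$. Define $\|\varphi\|$ to be the least value of $\sum\max\{0,-\chi(N_i)\}$ over embedded surfaces representing $\varphi$, where the $N_i$ are the components. The next result was proved by Jaco, Rubinstein and Tillmann~\cite{JRT3} for atoroidal manifolds, and by Nakamura~\cite{Na} as stated.

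\begin{Thm}\label{thm:Z2}
Let $Z$ be a closed, connected, orientable, irreducible 3--manifold, and let $\{0,\varphi_1,\varphi_2,\varphi_3\}$ be a subgroup of $H_2(Z;\Z_2)$ of rank two. Then
\[
c(Z)\ge 2+\|\varphi_1\|+\|\varphi_2\|+\|\varphi_3\| .
\]
\end{Thm}

\section{Normal tori}

Normal tori in $X$ may have exponentially many discs. We therefore measure a change in a torus by its perimeter rather than its area.

\begin{Def}[Disc move]
Two level tori differ by a \emph{disc move of perimeter $P$} if they coincide outside a disc in each, and the common boundary of these discs has length at most $P$.
\end{Def}

\begin{Def}[Fold move]
Suppose that a product $B=B_0\times I$ in $X$ meets the 2--skeleton in a union of fibres, and meets the level torus $F$ in its two \emph{sheets} $S=B_0\times\{0\}$ and $S'=B_0\times\{1\}$. Suppose also that:
\begin{enumerate}
\item each sheet is an essential annulus in $F$ with some discs, its \emph{holes}, removed;
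\item $\bd S\cup\bd S'$ has length at most $P$;
\item of the two annuli $R$ and $O$ in $F$ between the sheets, $R$ is crossed by an arc of length zero that is homotopic in $X$, with endpoints fixed, to a fibre of $B$.
\end{enumerate}
Let $F'$ be the union of $O$ and the annulus of $\bd B_0\times I$ with the same boundary. If $F'$ is a level torus, then $F$ and $F'$ differ by a \emph{fold move of perimeter $P$}. The \emph{slope} of the move is the slope of the sheets.
\end{Def}

We regard both relations as symmetric. We also allow either torus to be replaced by another with the same norm $|\cdot|_F$.

\begin{Thm}\label{thm:sweep}
There are disjoint level tori $F_0,\dots,F_r$, in this order, with $F_0\cup F_r=\bd X$ and $F_0$ bounding the solid torus with meridian $\mu_1$, such that:
\begin{enumerate}
\item each $F_i$ meets the tetrahedra of $\tri'$ in discs with at most $14$ sides;
\item $F_{i-1}$ and $F_i$ differ by a disc move or a fold move of perimeter $P_i$;
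\item $\sum P_i\le Cn$.
\end{enumerate}
\end{Thm}

\begin{proof}
By Kneser--Haken finiteness, $\bd X$ belongs to a maximal family of disjoint normal level tori, no two of which are normally parallel. These cut $X$ into \emph{slabs}. We cross one slab at a time.

\subsection{The starting surfaces}

Let $W$ be a slab. Suppose first that $W$ contains no vertex and no normal sphere. Let $G$ be the torus given by Theorem~\ref{thm:AN}, and let $Y$ be either half of $W$ cut along $G$. Both halves will be treated in the same way.

Otherwise, take the links of all vertices in $W$, or a single normal sphere in $W$ if there are no vertices. Let $Y$ be $W$ with the open balls bounded by these spheres removed.

In both cases, $Y$ contains no vertices. It meets the edges of $\tri'$ in \emph{segments}, the faces in rectangles and hexagons, and the tetrahedra in balls, called \emph{pieces}. A piece lies between two parallel normal discs, between four triangles, or between two triangles and a quadrilateral or octagon. It has at most seven segments, and these connect all of its discs. Each face of $\tri'$ contains at most one hexagon, counting all of the regions $Y$ together.

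In the first case, let $\sigma_0$ be the segment that joins the octagon to itself. In the second case, since $Y$ is connected, some segment $\sigma_0$ joins a torus of $\bd W$ to one of the spheres. Here let $G$ be the union of that torus and that sphere.

\subsection{Absorbing segments}

Let $\Sigma$ be a set of segments with both ends on $G$. Take the frontier in $Y$ of a thin regular neighbourhood of $G\cup\Sigma$. Remove its circles of intersection with faces by compression, compress it within the pieces until it meets them in discs, and discard any spheres missing the 2--skeleton. Call the result $G_\Sigma$, and call its discs \emph{cells}. A cell has at most $14$ sides.

A segment $\sigma\notin\Sigma$ is \emph{free} if its two ends lie on the same cell. In that case, $\sigma$ and an arc in the cell bound a disc $E$ in the corresponding piece, with interior disjoint from $G_\Sigma$. Adding $\sigma$ to $\Sigma$ changes $G_\Sigma$ by an isotopy across $E$, followed by compressions and deletions of spheres.

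We begin with $\Sigma=\{\sigma_0\}$, and afterwards add only free segments. In the first case $\sigma_0$ is itself free, and in the second it forms the connected sum of a torus with a sphere. Since $X$ is irreducible and level tori are incompressible, $G_\Sigma$ always consists of one level torus and some spheres. Each sphere bounds a ball on the side away from $G$. We ignore the segments in these balls. As $\Sigma$ grows, the tori can be taken disjoint and moving away from $G$.

Continue until no free segment has its ends on the torus. A piece has at most one segment on each edge of its tetrahedron. The exception is the piece containing the octagon, but absorbing $\sigma_0$ divides this into two parts with that property. Hence each cell of the final torus meets each edge of its tetrahedron at most once, so this torus is normal.

By maximality, it is normally parallel to a component of $\bd W$. The region between normally parallel tori contains no octagon and no normal sphere. So this component is the one that lies in $\bd Y\setminus G$. The tori obtained in this way therefore run from one side of $W$ to the other.

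\subsection{Parallelity bundles}

Call two segments \emph{equivalent} if they are connected by a chain of rectangles. Once one segment of a rectangle has been absorbed, the other is free. We may therefore absorb a whole equivalence class at a time, and we keep only the tori that occur between classes. Together with the starting tori and the boundaries of the slabs, these are the $F_i$.

Thicken the union of the segments in a class, the rectangles between them, and the pieces bounded by these rectangles and parallel discs. This gives an $I$--bundle $B$ over a connected surface $B_0$, meeting the 2--skeleton in fibres. Let $P$ be the total length of the curves bounding its horizontal boundary $\bd_hB$. These curves cross the 2--skeleton only along sides of hexagons, and they do so twice for each incidence of a segment of the class with a hexagon. Each class is absorbed at most once. Hence the sum of the numbers $P$ is at most six times the number of faces of $\tri'$, which gives (3).

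It remains to show that absorbing the class is a move of perimeter $P$. Let $F$ be the current torus, and suppose that the class contains a free segment, with disc $E$. Push $F$ across a regular neighbourhood of $B\cup E$ to obtain a surface $F^\sharp$. This can be done by isotopies along a maximal tree of rectangles, compressions along the other rectangles, and deletions of spheres. So $F^\sharp$ consists of a level torus and spheres.

The next torus in our sequence is obtained from the torus of $F^\sharp$ by replacing discs whose boundaries have length zero. Curves can be diverted around such discs at no cost, so this does not change the norm. It is thus enough to compare $F$ with $F^\sharp$.

\subsection{Case 1: $H_1(B)\to H_1(X)$ is zero}

The arc $E\cap F$ has length zero and is homotopic to a fibre. The union of $\bd_hB$ and a band along this arc is therefore a connected subsurface of $F$ in which every loop is null-homotopic. It lies in a disc bounded by one of its boundary curves, which has length at most $P$. The surface $F^\sharp$ contains the complement of this disc in $F$. So its torus component differs from $F$ by a disc move.

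The same conclusion holds for the class of $\sigma_0$ when $\sigma_0$ joins a torus to a sphere. Indeed, one sheet of $B$ lies on the sphere, so every loop in the other sheet is null-homotopic.

\subsection{Case 2: $H_1(B)\to H_1(X)$ is not zero}

A one-sided simple curve in $B_0$ is double covered by a simple curve in $F$. The class of the latter is primitive or zero, and is divisible by two, so it is zero. One-sided simple curves generate the rational homology of a non-orientable surface. Hence $B_0$ is orientable and $B=B_0\times I$.

The two sheets are disjoint, and each contains an essential curve of $F$. So each is an essential annulus with holes. The arc $E\cap F$ runs from one sheet to the other, and hence crosses one of the annuli between them. Call this annulus $R$ and the other $O$. The union of $O$ with the adjacent annulus of $\bd B_0\times I$ is a component of $F^\sharp$, and must be its torus. This is a fold move, and the proof is complete.
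\end{proof}

\section{Short curves}

We now find short essential curves on the tori of Theorem~\ref{thm:sweep}.

\begin{Thm}\label{thm:short}
There is a universal constant $C$ with the following property. Let $A\ge C$ and $K=C(n/A+1)$, and suppose that $D(\mu_1,\mu_2)>K$. Then there are indices $i_1\le i_2$ and slopes $\alpha_1,\alpha_2$ such that, for $j=1,2$,
\[
\alpha_j\ne\mu_j,\qquad |\alpha_j|_{F_{i_j}}\le A,\qquad D(\mu_j,\alpha_j)\le K .
\]
\end{Thm}

Fix $A$. A slope $\alpha$ is \emph{short} on $F$ if $|\alpha|_F\le A$, and is \emph{long} otherwise. The following observation will be used several times.
\begin{itemize}
\item[$(*)$] Suppose that a closed curve $c$ on $F$ meets the boundary of a disc, and that this boundary has length at most $P$. Close up each arc of $c$ outside the disc by a path along the boundary. The classes of the resulting loops sum to the class of $c$, and each loop is longer than its arc by at most $P$.
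\end{itemize}

\subsection{Twisting}

\begin{Def}[Twist]
Let $\alpha$ be long on $F$, with basis $(\alpha,\beta)$ as in \S\ref{sec:slopes}. Put
\[
t_\pm(F)=\min_{x\in\R}\Big(\frac{|\beta+x\alpha|_F}{A}\mp x\Big),
\qquad
\tw_F(\alpha)=\frac{t_-(F)-t_+(F)}{2}.
\]
\end{Def}

The minima exist because $\alpha$ is long, and they are attained at rational values of $x$. The triangle inequality gives $t_++t_-\ge0$. For a closed curve $c$ in the class $b\beta+k\alpha$, define
\[
w(c)=\ell(c)/A-k-b\,t_+(F).
\]
Then $w(c)\ge0$. This holds for $b>0$ by definition, for $b=0$ because $\alpha$ is long, and for $b<0$ because $t_-\ge -t_+$. Moreover, $w(c)=0$ for some curve with $b>0$. Call such a curve \emph{optimal}. The corresponding statements hold for $t_-$.

A fold move can change $t_+$ and $t_-$ by a great deal. The reason for the definition is that it changes them almost equally.

\begin{Lem}\label{lem:twist}
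Suppose that $F$ and $F'$ differ by a move of perimeter $P$, and that $\alpha$ is long on both. For a fold move, suppose also that $\alpha$ is its slope. Then
\[
|\tw_F(\alpha)-\tw_{F'}(\alpha)|\le CP/A .
\]
\end{Lem}

\begin{proof}
Consider a disc move first, and let $c$ be optimal on $F$. If $c$ misses the disc, then $t_+(F')\le t_+(F)$. Otherwise, one of the loops $c_1$ given by $(*)$ has $b\ge1$. Close up the rest of $c$ along the same boundary path to obtain a loop $c_2$. Then $w(c_1)+w(c_2)\le 2P/A$, and so $w(c_1)\le 2P/A$. Since $c_1$ also lies on $F'$, we have $t_+(F')\le t_+(F)+2P/A$. The argument is symmetric in $F$ and $F'$, and applies equally to $t_-$.

Now consider a fold move, with $F$ the torus containing the sheets. Charge a very large additional length for entering any hole. By the previous paragraph, applied to one hole at a time, this changes $t_\pm(F)$ by at most $2P/A$. So we may restrict attention to curves that avoid the holes. What remains of $F$ is the cyclic union of $O$, $S$, $R$ and $S'$. Changing the sign of $\beta$ if necessary, assume that $\beta$ passes through them in this order.

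Choose $u\in O\cap S$ off the 2--skeleton. Let $v\in S\cap R$ be an endpoint of the arc of length zero across $R$. Let $u'$ and $v'$ be the other ends of the fibres at $u$ and $v$. Choose a closed 1--form $\omega$ on $X$ that has periods $1$ on $\alpha$ and $0$ on $\beta$, and vanishes on the fibres of $B$. Give each path $c$ the two values $\ell(c)/A\mp\int_c\omega$.

Let $o_\pm$ be the infimum of the values of paths in $O$ from $u'$ to $u$, and let $s_\pm$ be the infimum for paths in $S$ from $u$ to $v$. A path in $S'$ from $v'$ to $u'$ is parallel to the reverse of a path in $S$ from $u$ to $v$. So the infimum for these paths is $s_\mp$. The infimum for paths in $R$ from $v$ to $v'$ is zero. Indeed, the given arc has value zero, and any other path differs from it by a loop whose class is a multiple of $\alpha$.

Concatenation gives $t_+(F)\le o_++s_++s_-$. Conversely, an optimal curve has four subarcs that cross $O$, $S$, $R$ and $S'$ in the positive direction, each staying in its own region. Join their ends to $u$, $v$, $v'$ and $u'$ along the boundary curves. This expresses the optimal curve as the sum of a loop made from the four arcs and some other loops, with total added length $O(P)$. The other loops have $w\ge0$, so the first has $w=O(P/A)$. Treating $t_-$ in the same way, we obtain
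\[
t_\pm(F)=o_\pm+s_++s_-+O(P/A).
\]
The torus $F'$ is the union of $O$ and an annulus crossed by the fibre at $u$, which has length zero. The same argument gives $t_\pm(F')=o_\pm+O(P/A)$. The term $s_++s_-$ cancels in the twist, and the lemma follows.
\end{proof}

\subsection{A walk in the Farey tessellation}

If $\alpha$ is long on $F$, put $\tau_F(\alpha)=\tau(\alpha,\tw_F(\alpha))$. If $\alpha$ is short, let $\tau_F(\alpha)$ be any triangle with vertex $\alpha$. A \emph{walk} is a sequence of triangles, each adjacent to the next. Crossing an edge is \emph{free for $F$} if one of its endpoints is short on $F$.

\begin{Lem}\label{lem:switch}
Suppose that $|\alpha|_F\le L$ and $|\nu|_F\le L$. Then there is a walk from $\tau_F(\alpha)$ to $\tau_F(\nu)$ in which all but at most $CL/A$ crossings are free for $F$.
\end{Lem}

\begin{proof}
We may assume that $\nu\ne\alpha$. Let $x$ be the $\alpha$--coordinate of $\nu$. First walk around $\alpha$ from $\tau_F(\alpha)$ to $\tau(\alpha,x)$. This is free if $\alpha$ is short. If $\alpha$ is long, then $|\beta+x\alpha|_F\le L$ gives $t_\pm\le L/A\mp x$. Together with $t_++t_-\ge0$, this shows that $|\tw_F(\alpha)-x|\le L/A$. As $L>A$, at most $2L/A$ crossings are needed. Do the same at $\nu$.

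If $\Delta(\alpha,\nu)=1$, at most the edge $\alpha\nu$ remains to be crossed, and this is free unless $L>A$. Otherwise, follow the geodesic from $\alpha$ to $\nu$. The continued fraction algorithm gives primitive classes $\delta_0=\alpha,\delta_1,\dots,\delta_{k+1}=\pm\nu$ and integers $a_j\ge1$ with
\[
\delta_{j+1}=\delta_{j-1}+a_j\delta_j ,
\]
such that the geodesic passes in turn through $a_j$ triangles with vertex $\delta_j$.

Write $\delta_j=y_j\delta_0+z_j\delta_{k+1}$. The $z_j$ increase from $0$ to $1$, and $a_jz_j=z_{j+1}-z_{j-1}$. The $y_j$ alternate in sign, their absolute values decrease from $1$ to $0$, and $a_j|y_j|=|y_{j-1}|-|y_{j+1}|$. Both sums telescope, so $\sum a_j|\delta_j|_F\le4L$. Hence the sum of the $a_j$ for which $\delta_j$ is long is at most $4L/A$. All other crossings are free.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:short}]
Run through $F_0,\dots,F_r$, carrying a \emph{current slope} $\alpha$. From time to time we \emph{switch} to another slope on the same torus. The \emph{size} of a switch is the larger of the norms of the two slopes. Start with $\mu_1$, and switch at once to a shortest slope on $F_0$. Before each move, we will have $|\alpha|_F\le\frac32\sys(F)$. There are two cases for a move of perimeter $P$ from $F$ to $F'$.

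Suppose that $P\ge\sys(F)/10$, as is true of every fold move. Then some slope $\nu$ has norm at most $11P$ on both tori. For a fold move, take its slope. For a disc move, apply $(*)$ to a shortest essential curve on $F$. Switch to $\nu$, make the move, and then switch to a shortest slope on $F'$. Both switches have size at most $15P$.

Suppose instead that $P<\sys(F)/10$, so this is a disc move. Apply $(*)$ to a shortest curve of slope $\alpha$. If two of the loops were essential, then $|\alpha|_F\ge2(\sys(F)-P)>\frac32\sys(F)$. So exactly one is essential, and $|\alpha|_{F'}\le|\alpha|_F+P$. Also $\sys(F')\ge\sys(F)-P$, again by $(*)$. Thus $|\alpha|-\sys$ increases by at most $2P$. Keep $\alpha$ unless $|\alpha|_{F'}>\frac32\sys(F')$, in which case switch to a shortest slope. The size of this switch is less than $3(|\alpha|_{F'}-\sys(F'))$. That is at most six times the total perimeter of the moves made since the previous switch.

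On reaching $F_r$, switch to $\mu_2$. The first and last switches have bounded size. By Theorem~\ref{thm:sweep}, the sizes of all switches sum to $O(n)$.

We now form a walk from a triangle at $\mu_1$ to a triangle at $\mu_2$. At each switch, use Lemma~\ref{lem:switch}. Between two switches, the slope $\alpha$ is constant on some tori $F_i,\dots,F_j$, and we walk around $\alpha$ from $\tau_{F_i}(\alpha)$ to $\tau_{F_j}(\alpha)$. If $\alpha$ is short on one of these tori, all of these crossings are free for that torus. Otherwise, Lemma~\ref{lem:twist} bounds their number by
\[
1+C(P_{i+1}+\dots+P_j)/A .
\]
In the latter case the next switch has size greater than $A$, so this happens only $O(n/A)$ times. Altogether, at most $K$ crossings are not free, if the constant in $K$ is large enough. Label each free crossing with the index of its torus and a short endpoint of its edge. The indices do not decrease along the walk.

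The walk crosses every edge separating $\mu_1$ from $\mu_2$. There are more than $K$ of these, and none has $\mu_1$ or $\mu_2$ as an endpoint. So some label has a slope different from both meridians. Let $(i_1,\alpha_1)$ be the first label whose slope is not $\mu_1$, and let $(i_2,\alpha_2)$ be the last whose slope is not $\mu_2$. Then $i_1\le i_2$.

Every edge separating $\mu_1$ from $\alpha_1$ is crossed before the label $(i_1,\alpha_1)$ appears. Such a crossing is not free, since the edge does not end at $\mu_1$. Hence $D(\mu_1,\alpha_1)\le K$. Similarly, $D(\mu_2,\alpha_2)\le K$.
\end{proof}

\section{Branched covers}

The next result converts two short curves into a lower bound with the correct leading coefficient.

\begin{Thm}\label{thm:cover}
Suppose that $i_1\le i_2$, and that $\alpha_j\ne\mu_j$ is a slope of norm at most $A$ on $F_{i_j}$, for $j=1,2$. Then
\[
n\ge D(\mu_1,\mu_2)-D(\mu_1,\alpha_1)-D(\mu_2,\alpha_2)-CA .
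\]
\end{Thm}

If $i_1=i_2$, we use two parallel copies of the torus. Let $\Lambda$ be the link consisting of three parallel shortest simple curves of slope $\alpha_1$ on the first torus, and three of slope $\alpha_2$ on the second. The proof needs two lemmas.

\begin{Lem}\label{lem:link}
There is a triangulation of $M$ with at most $n+CA$ tetrahedra that contains $\Lambda$ in its 1--skeleton.
\end{Lem}

\begin{proof}
The link misses the edges of $\tri$. It consists of at most $6A$ arcs, each in a cell of one of the tori. Call a tetrahedron of $\tri$ \emph{marked} if it meets $\Lambda$. Subdivide each marked tetrahedron separately: first as in $\tri'$, then along the cells that meet $\Lambda$, and then along $\Lambda$. The first subdivision has bounded size, and the cells are disjoint and have boundedly many sides. So the total number of incidences between faces of all dimensions is $O(A)$. The new arcs on the two sides of a face of $\tri$ are disjoint or equal, so this remains true after taking their common refinement.

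We must avoid subdividing the unmarked tetrahedra. In each face of a marked tetrahedron, shrink the subdivision away from the three edges, fixing the vertices. This leaves a bigon along each edge. In a marked tetrahedron, the two bigons along an edge, together with a third bigon in the interior, cut off a ball. The rest of the tetrahedron carries the old subdivision, with each original edge widened to a bigon. Now no edge of $\tri$ is subdivided. Wherever a marked tetrahedron meets an unmarked one, insert a triangular pillow between the subdivided face and the original face.

The result is a decomposition of $M$ into the unmarked tetrahedra and some balls, whose boundaries have total size $O(A)$. Cone each new 2--cell, and then each new 3--cell, from an interior point.
\end{proof}

Each slope represents one of the three non-zero classes in $H_1(T^2;\Z_2)$. \emph{Colour} a Farey edge with the class $\gamma$ that is represented by neither endpoint. Let $D_\gamma$ count the separating edges of colour $\gamma$, so that $D=\sum_\gamma D_\gamma$. No such edge ends at a slope in the class $\gamma$. Hence $D_\gamma$ satisfies the triangle inequality on the set of all triangles and all slopes in that class. Two slopes in the class $\gamma$ with $\Delta=2$ are the vertices opposite an edge, so they have $D_\gamma=1$.

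The second lemma is essentially due to Bredon and Wood~\cite{BW}.

\begin{Lem}\label{lem:BW}
Let $N$ be a compact surface properly embedded in $T^2\times I$. Suppose it meets each boundary torus in an odd number of curves, all essential, with slopes $\nu$ and $\nu'$. Then there are slopes $\nu=\nu_0,\dots,\nu_h=\nu'$ with $\Delta(\nu_{j-1},\nu_j)=2$, such that $N$ contains $h$ disjoint once-punctured M\"obius bands whose boundary curves are essential in $T^2\times I$.

In particular, if $N$ has no sphere components and $\gamma$ is the class of $\nu$, then $-\chi(N)\ge D_\gamma(\nu,\nu')$.
\end{Lem}

\begin{proof}
Make the height function Morse on $N$, with distinct critical values. Each regular level contains an odd number of essential curves, and so has a slope. The slope can change only at a saddle that joins the two sides of the only essential curve. The new slope then meets the old one twice, and the nearby component of $N$ is a once-punctured M\"obius band. Each such band has $\chi=-1$. The complement of the bands has no disc components, which gives the last statement.
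\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Write $M=V_1\cup(T^2\times I)\cup V_2$, where $V_j$ is a Heegaard solid torus containing the three curves of slope $\alpha_j$.

\subsection{The cover}

Since $\alpha_j\neq\mu_j$, there is a Seifert fibration of $V_j$ in which these three curves are regular fibres. Its base is a disc with one cone point of order $m_j=\Delta(\alpha_j,\mu_j)\ge1$. Make the images of the three curves into cone points of order three, and cap off the boundary with a disc. The orbifold $S^2(m_j,3,3,3)$ is finitely covered by a closed orientable surface of positive genus. After passing to further covers, the degree is the same number $d$ for $j=1,2$, and is divisible by $2m_1m_2$.

Remove the $d$ preimages of the capping disc to obtain a surface $\Sigma_j$ with $\chi(\Sigma_j)\le-d$. Pulling back the fibration gives a cover $Y_j=\Sigma_j\times S^1\to V_j$, branched over the three curves. It is a homeomorphism on each boundary torus. Joining $Y_1$ to $Y_2$ by $d$ copies of $T^2\times I$ gives a cover $Z\to M$ of degree $d$, branched over $\Lambda$. The manifold $Z$ is closed, connected, orientable and irreducible, and the tori $\bd Y_j$ are incompressible in it. By Lemma~\ref{lem:link},
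\begin{equation}\label{eq:upper}
c(Z)\le d\,(n+CA).
\end{equation}

Let $\xi_j$ be the $\alpha_j$--coordinate of $\mu_j$. Let $\beta_j^1,\dots,\beta_j^d$ be the copies on $\bd Y_j$ of the basis element paired with $\alpha_j$. The preimage of a meridian disc of $V_j$ shows that
\begin{equation}\label{eq:euler}
\sum_{k=1}^d\beta_j^k=-d\,\xi_j\,\alpha_j
\end{equation}
in the torsion-free group $H_1(Y_j)$. Both $d$ and $d\xi_j$ are even integers. Hence, for each $\gamma\in H_1(T^2;\Z_2)$, the sum of the $d$ copies of $\gamma$ bounds in $Y_1$ and in $Y_2$. So there is a class $\varphi_\gamma\in H_2(Z;\Z_2)$ that meets each copy of $T^2$ in $\gamma$. Choose these classes for a basis and extend linearly. This gives a subgroup of rank two.

\subsection{Surfaces in the cover}

Fix $\gamma\neq0$, and let $N$ be a surface realising $\|\varphi_\gamma\|$. Since $Z$ is irreducible and is not $\R P^3$, we may assume that $N$ has no compressing discs and no components that are spheres or projective planes. Thus $\|\varphi_\gamma\|=-\chi(N)$. We put $N$ in the usual normal form for one-sided surfaces in Seifert fibred spaces (compare~\cite{Fr}).

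Let $Y=Y_1\cup Y_2$. Isotope $N$ to meet $\bd Y$ in essential curves. Then $N\cap Y$ has no compressing discs and no disc components. Among all such positions, first maximise $\chi(N\cap Y)$ and then minimise the number of curves.

We claim that $N\cap Y$ has no boundary compression. The arc of such a disc on $\bd Y$ would have to cross an annulus of $\bd Y\setminus N$. If it joined two different curves, they would bound a boundary parallel annulus of $N\cap Y$, which could be pushed out of $Y$. If it joined the two sides of one curve, the boundary compression would leave an essential curve and increase $\chi(N\cap Y)$. Both are impossible.

Cut $Y_j$ into a solid torus $U$ along $1-\chi(\Sigma_j)\ge d+1$ vertical annuli, and isotope $N\cap Y_j$ to meet these minimally. Then $\bd U$ is a cyclic union of vertical annuli, each meeting $N$ in essential circles only or in spanning arcs only. The number $e_j\ge0$ of arcs is the same in each of them. Let $\nu_j^k$ be the slope of $N$ on the $k$th component of $\bd Y_j$. It lies in the class $\gamma$.

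Put $\kappa_j=0$ if $\alpha_j$ is in the class $\gamma$, and $\kappa_j=\frac12$ otherwise. We will define numbers $x_j^1,\dots,x_j^d$, with mean $\bar x_j$, such that
\begin{equation}\label{eq:piece}
-\chi(N\cap Y_j)\;\ge\;\sum_{k=1}^d D_\gamma\big(\nu_j^k,\tau(\alpha_j,x_j^k)\big)+d\,\kappa_j\,|\bar x_j-\xi_j| .
\end{equation}

If $e_j=0$, then every $\nu_j^k$ equals $\alpha_j$. Take $x_j^k=\xi_j$, so that the right side of \eqref{eq:piece} is zero.

If $e_j>0$, let $x_j^k$ be the $\alpha_j$--coordinate of $\nu_j^k$. As $\Delta(\alpha_j,\nu_j^k)\le e_j$, each term of the sum is at most $e_j$, by \S\ref{sec:slopes}. The surface $N\cap U$ has at most $e_j$ components, and each has boundary. If it contains $h$ disjoint M\"obius bands, then $\chi(N\cap U)\le e_j-h$. Therefore
\[
-\chi(N\cap Y_j)\ge(d+1)e_j-(e_j-h)=d\,e_j+h .
\]
This proves \eqref{eq:piece} when $\kappa_j=0$.

When $\kappa_j=\frac12$, the number $e_j$ is odd. Outside a slightly smaller copy of $U$, the surface $N\cap Y_j$ can be taken transverse to the fibres, and so it is oriented by $\Sigma_j$. Its boundary is null-homologous. By \eqref{eq:euler}, the $\alpha_j$--coordinates of $N\cap\bd U$ and of the meridian of $U$ therefore differ by $d\,|\bar x_j-\xi_j|$. Apply Lemma~\ref{lem:BW} to the complement in $U$ of a thin neighbourhood of its core. All slopes in the resulting sequence meet $\alpha_j$ an odd number of times, so consecutive coordinates differ by at most two. Hence we may take $h\ge\frac d2|\bar x_j-\xi_j|$, and \eqref{eq:piece} follows.

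\subsection{Adding up}

Define $f_\gamma(x_1,x_2)=D_\gamma\big(\tau(\alpha_1,x_1),\tau(\alpha_2,x_2)\big)$. By Lemma~\ref{lem:BW}, the $k$th copy of $T^2\times I$ contributes at least $D_\gamma(\nu_1^k,\nu_2^k)$ to $-\chi(N)$. With \eqref{eq:piece} and the triangle inequality, this gives
\[
\|\varphi_\gamma\|\ge\sum_{k=1}^d f_\gamma(x_1^k,x_2^k)+d\,\kappa_1|\bar x_1-\xi_1|+d\,\kappa_2|\bar x_2-\xi_2| .
\]

The triangles with vertex $\alpha_j$ form a line in the dual tree, whose edges alternate between the two colours other than the class of $\alpha_j$. If $\alpha_1\ne\alpha_2$, the two lines share at most one edge. Then $f_\gamma$ differs by a universally bounded amount from a function of the form
\[
\kappa_1|x_1-u_1|+\kappa_2|x_2-u_2|+u_0 .
\]
If $\alpha_1=\alpha_2$, it differs by a bounded amount from $\kappa_1|x_1-x_2|$. In both cases, the comparison function is convex and is $\kappa_j$--Lipschitz in $x_j$. Jensen's inequality now gives
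\[
\|\varphi_\gamma\|\ge d\,\big(f_\gamma(\xi_1,\xi_2)-C\big).
\]

Put $\tau_j=\tau(\alpha_j,\xi_j)$. Sum over the three colours, and apply Theorem~\ref{thm:Z2} and \eqref{eq:upper}. After dividing by $d$, we obtain
\[
n+CA\ge D(\tau_1,\tau_2)-C .
\]
An edge separating $\mu_1$ from $\mu_2$ either separates $\tau_1$ from $\tau_2$, or separates $\mu_j$ from $\tau_j$ for some $j$. In the latter case it separates $\mu_j$ from $\alpha_j$, by \S\ref{sec:slopes}. Since $A\ge1$, this completes the proof.
\end{proof}

\begin{Exa}[Circle bundles]
Let $M=L(p,1)$, and let $\alpha_1=\alpha_2$ be the slope of the Hopf fibre. Then $Z$ is a circle bundle with Euler number $\pm dp$. One of the three classes is vertical. Each of the other two has norm at least $d(p/2-C)$. So the cover detects about $p$ tetrahedra per sheet, even when $p$ is odd and $M$ has no $\Z_2$--homology in dimension two.
\end{Exa}

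\section{Elliptic manifolds}

We now combine the three steps.

\begin{Thm}\label{thm:main}
There is a universal constant $C$ such that, for all coprime $p,q$ with $0<q<p$ and $p>3$,
\[
s(p,q)-C\sqrt{s(p,q)}\;\le\;c(L(p,q))\;\le\;s(p,q)-3 .
\]
\end{Thm}

\begin{proof}
Write $s=s(p,q)$. The upper bound is given by the layered triangulation~\cite{JR,Ma}. For the lower bound, we may assume that $s$ is larger than any fixed constant. For the spaces $L(4k,2k\pm1)$, the upper bound is attained~\cite{JRT2}. So assume that Theorem~\ref{thm:LS} applies, and let $\tri$ be a minimal triangulation. It has $n\le s$ tetrahedra.

Take $A=\sqrt s$. The number $K$ in Theorem~\ref{thm:short} is then $O(\sqrt s)$, which is less than $D(\mu_1,\mu_2)=s-1$ by \eqref{eq:D}. Theorems~\ref{thm:short} and~\ref{thm:cover} give
\[
n\ge s-1-2K-CA\ge s-C\sqrt s .\qedhere
\]
\end{proof}

\begin{Exa}[The two extremes]
For $L(p,1)$, there is a single partial quotient, and the complexity is $p-O(\sqrt p)$ for every $p$. If $p$ and $q$ are consecutive Fibonacci numbers, then the complexity is $\log_\phi p-O(\sqrt{\log p})$, where $\phi$ is the golden ratio.
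\end{Exa}

Jaco and Rubinstein~\cite{JR} also conjectured that the smallest layered triangulation of a solid torus is minimal among all triangulations with the same boundary. Let $\tau$ be a one-vertex triangulation of the boundary, viewed as a Farey triangle, and let $\mu$ be the meridian. The layered triangulation has $D(\tau,\mu)+O(1)$ tetrahedra.

\begin{Coro}
Every triangulation of the solid torus extending $\tau$ has at least $D(\tau,\mu)-C\sqrt{D(\tau,\mu)}$ tetrahedra.
\end{Coro}

\begin{proof}
We may assume that $D(\tau,\mu)$ is large. Let $\mu'$ be the slope obtained by flipping $\tau$ across a side that does not separate it from $\mu$. Attach a solid torus with meridian $\mu'$, using a bounded number of tetrahedra. Since $D(\mu,\mu')\ge D(\tau,\mu)$, Theorem~\ref{thm:main} applied to the resulting lens space gives the bound.
\end{proof}

Every elliptic 3--manifold with non-cyclic fundamental group is a Dehn filling $Q(\mu)$, where $Q$ is either the orientable $I$--bundle over the Klein bottle or the exterior of the trefoil. Fix a triangulation of each $Q$ that restricts to a one-vertex triangulation $\tau$ of its boundary.

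\begin{Coro}
If $Q(\mu)$ has finite non-cyclic fundamental group, then
\[
c(Q(\mu))=D(\tau,\mu)+O\big(1+\sqrt{D(\tau,\mu)}\,\big).
\]
\end{Coro}

\begin{proof}
Attaching a layered solid torus gives the upper bound. For the lower bound, it suffices by Theorem~\ref{thm:main} to find a lens space that covers $Q(\mu)$ with degree $d\le60$ and has $s=d\,D(\tau,\mu)+O(1)$.

The $I$--bundle is double covered by $T^2\times I$, and the deck transformation acts on slopes by reflection in a fixed Farey edge. So $Q(\mu)$ is double covered by a lens space whose meridians are $\mu$ and its reflection. These are separated by $2D(\tau,\mu)+O(1)$ edges.For the trefoil, $Q(\mu)$ is Seifert fibred over $S^2(2,3,k)$, where $k\le5$ is the intersection number of $\mu$ with the fibre. Its Euler number $e$ satisfies $|e|=D(\tau,\mu)+O(1)$. The universal cover of the base orbifold has degree $d\le60$, and pulling back the fibration gives the lens space $L(d|e|,1)$.
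\end{proof}

\begin{thebibliography}{99}

\bibitem{An} S. Anisov, \emph{Cut loci in lens manifolds}, C. R. Math. Acad. Sci. Paris \textbf{342} (2006).

\bibitem{BW} G. E. Bredon and J. W. Wood, \emph{Non-orientable surfaces in orientable 3--manifolds}, Invent. Math. \textbf{7} (1969).

\bibitem{Cha} J. C. Cha, \emph{A topological approach to Cheeger--Gromov universal bounds for von Neumann $\rho$--invariants}, Comm. Pure Appl. Math. \textbf{69} (2016).

\bibitem{Fr} C. Frohman, \emph{One-sided incompressible surfaces in Seifert fibered spaces}, Topology Appl. \textbf{23} (1986).

\bibitem{Gu} F. Gu\'eritaud, \emph{Delaunay triangulations of lens spaces}, preprint, 2009.

\bibitem{HS} W. Hobkirk and J. Spreer, \emph{The complexity of $L(3n,1)$}, arXiv:2611.41185.

\bibitem{HRST} C. D. Hodgson, J. H. Rubinstein, H. Segerman and S. Tillmann, \emph{Triangulations of 3--manifolds with essential edges}, Ann. Fac. Sci. Toulouse Math. \textbf{24} (2015), arXiv:1412.0401.

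\bibitem{JR} W. Jaco and J. H. Rubinstein, \emph{Layered-triangulations of 3--manifolds}, arXiv:math/0603601.

\bibitem{JRST} W. Jaco, J. H. Rubinstein, J. Spreer and S. Tillmann, \emph{On minimal ideal triangulations of cusped hyperbolic 3--manifolds}, J. Topol. \textbf{13} (2020).

\bibitem{JRT1} W. Jaco, J. H. Rubinstein and S. Tillmann, \emph{Minimal triangulations for an infinite family of lens spaces}, J. Topol. \textbf{2} (2009).

\bibitem{JRT2} W. Jaco, J. H. Rubinstein and S. Tillmann, \emph{Coverings and minimal triangulations of 3--manifolds}, Algebr. Geom. Topol. \textbf{11} (2011).

\bibitem{JRT3} W. Jaco, J. H. Rubinstein and S. Tillmann, \emph{$\Z_2$--Thurston norm and complexity of 3--manifolds}, Math. Ann. \textbf{356} (2013).

\bibitem{LP1} M. Lackenby and J. S. Purcell, \emph{The triangulation complexity of fibred 3--manifolds}, Geom. Topol. \textbf{28} (2024).

\bibitem{LP2} M. Lackenby and J. S. Purcell, \emph{The triangulation complexity of elliptic and sol 3--manifolds}, Math. Ann. \textbf{390} (2024).

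\bibitem{LS} M. Lackenby and S. Schleimer, \emph{Recognising elliptic manifolds}, arXiv:2205.08802.

\bibitem{Ma} S. V. Matveev, \emph{Complexity theory of three-dimensional manifolds}, Acta Appl. Math. \textbf{19} (1990).

\bibitem{MP} S. V. Matveev and E. L. Pervova, \emph{Lower bounds for the complexity of three-dimensional manifolds}, Dokl. Akad. Nauk \textbf{378} (2001).

\bibitem{Na} K. Nakamura, \emph{The complexity of prime 3--manifolds and the first $\Z/2\Z$--cohomology of small rank}, arXiv:1712.02607.

\bibitem{Ru} J. H. Rubinstein, \emph{Polyhedral minimal surfaces, Heegaard splittings and decision problems for 3--dimensional manifolds}, in: Geometric topology (Athens, GA, 1993), Amer. Math. Soc., 1997.

\bibitem{Sc} S. Schleimer, \emph{Almost normal Heegaard splittings}, Ph.D. thesis, University of California, Berkeley, 2001.

\bibitem{Schr} A. Schrijver, \emph{Graphs on the torus and geometry of numbers}, J. Combin. Theory Ser. B \textbf{58} (1993).

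\bibitem{St} M. Stocking, \emph{Almost normal surfaces in 3--manifolds}, Trans. Amer. Math. Soc. \textbf{352} (2000).

\bibitem{Tho} A. Thompson, \emph{Thin position and the recognition problem for $S^3$}, Math. Res. Lett. \textbf{1} (1994).

\bibitem{Thu} W. P. Thurston, \emph{A norm for the homology of 3--manifolds}, Mem. Amer. Math. Soc. \textbf{59} (1986), no.~339.

\end{thebibliography}

\end{document}
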